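\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{The Dimension of Harmonic Measure near the Fuchsian Locus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Makarov's theorem fails for quasi-Fuchsian groups acting on $\R^n\cup\{\infty\}$, for every $n\geq3$. There are such groups whose limit set has harmonic measure of dimension greater than $n-1$ from one side and less than $n-1$ from the other. Along any analytic deformation of a closed hyperbolic $n$-manifold group, the dimension has vanishing first and second variations. Its third variation is a positive dimensional constant times the mean of $\tr B^3$, where $B$ is the Codazzi tensor of the deformation.

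The argument starts from a flux identity for Green's function in which the quadratic terms cancel. A blow-up determines the first variation of the Hessian of Green's function, and equidistribution of horospheres turns the remaining cubic term into an integral over the frame bundle. We evaluate this integral for bending deformations and reach all other deformations by invariant theory.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Harmonic measure on the limit set of a classical quasi-Fuchsian group is well understood. Unless the limit set is a round circle, it has Hausdorff dimension greater than one (Bowen \cite{Bowen}). The second variation of this dimension at the Fuchsian locus is a multiple of the Weil--Petersson metric (Bridgeman--Taylor \cite{BT}, McMullen \cite{McM}). Harmonic measure, in contrast, has dimension exactly one from either side, as it does for every simply connected plane domain (Makarov \cite{Mak}). Its finer behavior on dynamically defined curves is also known (Przytycki--Urba\'nski--Zdunik \cite{PUZ}, Bishop--Jones \cite{BiJ}).

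In $\R^n$ with $n\geq3$ the dimension of harmonic measure depends on the domain. Bourgain \cite{Bou} proved that it stays a definite amount below $n$. Badger and Jain \cite{BaJ} recently lowered the bound to less than $n-1+e^{-2}$. Wolff \cite{Wolff} built snowflake domains in $\R^3$ for which it is greater than two, and others for which it is less than two. Lewis, Verchota and Vogel \cite{LVV} extended his construction to all dimensions and to both sides of the boundary. These snowflakes are made by adding a chosen bump at widely separated scales, so that each generation can be analyzed alone.

It is natural to ask whether Makarov's theorem survives for the higher-dimensional surfaces that come from conformal dynamics, namely the limit sets of quasi-Fuchsian groups. They move in finite-dimensional families, and one can neither choose the bump nor separate the scales. The work of Kenig and Toro \cite{KT} on locally flat domains shows that the dimension tends to $n-1$ at the Fuchsian locus. To our knowledge, it was not known whether it ever differs from $n-1$. We show that it does, and we compute the leading term.

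Let $\BB\subset\R^n$ be the unit ball with its hyperbolic metric $g$, let $\Sp=\partial\BB$, and let $M=\Gamma\backslash\BB$ be a closed oriented hyperbolic manifold. Consider a real analytic family $\rho_t$ of representations of $\Gamma$ into the M\"obius group of $\R^n\cup\{\infty\}$, with $\rho_0$ the inclusion. For small $t$ the limit set $\Lambda_t$ is a topological sphere. It separates a domain $\Omega_t^+\ni0$ from a domain $\Omega_t^-\ni\infty$. Let $\omega_t^\pm$ be their harmonic measures. The tangent vector of the family is recorded by a trace-free Codazzi tensor $B$ on $M$, defined in Section \ref{sec:codazzi}.

\begin{thm}\label{thm:main}
For every $n\geq3$ there is a constant $\kappa_n>0$ such that, for every closed oriented hyperbolic $n$-manifold $M$ and every family $\rho_t$ as above,
\[
\dim\omega_t^\pm=n-1\pm\frac{\kappa_n\,t^3}{\vol M}\int_M\tr(B^3)\,d\vol+o(t^3).
\]
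\end{thm}

The formula is meant pointwise. For $\omega_t^\pm$-almost every $p$, both the lower and the upper limit of $\log\omega_t^\pm(B(p,r))/\log r$ as $r\to0$ have this expansion, with an error that is uniform in $p$. The same expansion therefore holds for the lower and upper Hausdorff dimensions of the measure.

\begin{thm}\label{thm:examples}
For every $n\geq3$ there is a closed hyperbolic $n$-manifold with a bending deformation $\rho_t$ such that, for all small $t>0$,
\[
\dim\omega_t^-<n-1<\dim\omega_t^+ .
\]
One may take for $\Gamma$ the principal congruence subgroup of any sufficiently large integer level in $\mathrm{SO}_0(x_1^2+\dots+x_n^2-\sqrt2\,x_0^2;\ \mathbb Z[\sqrt2])$.
\end{thm}

The proof combines potential theory with the homogeneous dynamics of the frame bundle of $M$. Its main steps are the following.
\begin{itemize}
\item We study moments of the gradient of Green's function over its level sets. A divergence identity shows that their growth is governed by a cubic polynomial in the Hessian. Wolff discovered that the effect of a single small bump is cubic in its slope, and our identity is an exact form of that cancellation. Flux and curvature of level sets are also central in \cite{BaJ}.
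\item Because of the cancellation, the third variation of the dimension requires only the first variation of the Hessian. We obtain it by blowing up the limit set with the group action.
\item The level sets become horospheres as $t\to0$. These equidistribute, so the cubic term converges to an integral over the frame bundle.
\item For bending along a hypersurface with a wide collar, the integral is dominated by the contribution of one spherical cap. Its sign comes from a computation with radial functions, of the kind used in \cite{Wolff,LVV}.
\item Finally, integration by parts reduces every invariant cubic integral in $B$ and its derivatives to $\int\tr B^3$. The bending case then determines the sign of the constant $\kappa_n$.
\end{itemize}

We do not decide whether the dimension differs from $n-1$ when $\int_M\tr B^3=0$. Nor do we obtain a numerical value for the excess in Theorem \ref{thm:examples}.

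\paragraph{Structure of the article:} Section 2 introduces limit maps, Codazzi tensors and a matrix-valued function on the frame bundle. Section 3 contains two general facts about harmonic functions. In Section 4 we express the third variation as an integral over the frame bundle. Sections 5 and 6 treat bending as a model case and prove Theorem \ref{thm:examples}. Section 7 completes the proof of Theorem \ref{thm:main}.

\section{Background and notation}

We discuss limit sets in Section \ref{sec:limit}, Codazzi tensors in Section \ref{sec:codazzi}, and the frame bundle in Section \ref{sec:frames}.

Points of $\R^n$ are written $X=(x,z)\in\R^{n-1}\times\R$. We put $\UU=\{z>0\}$, $e_n=(0,1)$ and $z^+=\max(z,0)$. Euclidean balls are denoted $B(p,r)$, and $B_r=B(0,r)$. Through Section 4, constants $C$ may depend on $n$ and on the family $\rho_t$, but not on $t$.

\subsection{Limit sets and harmonic measure}\label{sec:limit}

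We use the following special case of the analytic dependence of limit maps.

\begin{thm}[Bridgeman--Canary--Labourie--Sambarino {\cite[Theorem 6.1]{BCLS}}]
There is $\alpha\in(0,1)$ such that, for small $t$, the representation $\rho_t$ is convex cocompact, and the equivariant homeomorphisms $\xi_t:\Sp\to\Lambda_t$ depend analytically on $t$ in the H\"older space $C^\alpha$.
\end{thm}

Thus $\xi_t(p)=p+t\dot\xi(p)+O(t^2)$ uniformly. We call
\[
\varphi(p)=\langle\dot\xi(p),p\rangle\in C^\alpha(\Sp)
\]
the \emph{outward displacement}. The domain $\Omega_t:=\Omega_t^+$ is invariant under $\rho_t(\Gamma)$, has boundary $\Lambda_t$, and satisfies
\begin{equation}\label{eq:annulus}
B_{1-C|t|}\subset\Omega_t\subset B_{1+C|t|}.
\end{equation}

If $h$ is a M\"obius map from $\BB$ or $\UU$ onto $\BB$, the outward component of the vector field $h^*\dot\xi$ is
\[
h^*\varphi:=(\varphi\circ h)/|h'| .
\]
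A function is \emph{trivial} if it is the normal component of an infinitesimal M\"obius transformation of $\R^n\cup\{\infty\}$. On $\Sp$ the trivial functions are spanned by the spherical harmonics of degree at most one. On $\partial\UU$ they are spanned by $1$, the $x_i$ and $|x|^2$. Differentiating $\xi_t\circ\gamma=\rho_t(\gamma)\circ\xi_t$ shows that $\gamma^*\varphi-\varphi$ is trivial for every $\gamma\in\Gamma$.

Let $v$ be Green's function of $\Omega_t$ with pole $0$, extended by zero. Its Laplacian away from the pole is $\omega_t:=\omega_t^+$. Conjugating $\rho_t$ by the inversion in $\Sp$ exchanges the two domains and replaces $\varphi$ by $-\varphi$. By the Kelvin transform, the inversion preserves harmonic measure up to a smooth positive density. It therefore suffices to treat $\omega_t^+$.

\subsection{Codazzi tensors}\label{sec:codazzi}

Define a function and a symmetric tensor on the hyperbolic space $\BB$ by
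\begin{equation}\label{eq:B}
u(X)=\int_{\Sp}\left(\frac{1-|X|^2}{|X-p|^2}\right)^{n}\varphi(p)\,dp,
\qquad B=\Hess_g u-u\,g .
\end{equation}
The map $\varphi\mapsto u$ commutes with isometries, which act on $\varphi$ by the pullback above. The kernel satisfies $\Delta_g u=nu$, so $B$ is trace-free. Since the curvature is $-1$, the tensor $\nabla B$ is totally symmetric; that is, $B$ is Codazzi.

The value $B(0)$ is an $\mathrm O(n)$-equivariant linear function of $\varphi$ with values in trace-free symmetric matrices. Hence it vanishes on trivial functions, and by equivariance so does all of $B$. It follows that $B$ descends to $M$. Up to normalization, this is the Codazzi tensor that represents the infinitesimal deformation in the sense of Lafontaine \cite{Laf}.

\subsection{The frame bundle}\label{sec:frames}

Let $\Pi(X,y)=c_nz\,|X-y|^{-n}$ be the Euclidean Poisson kernel of $\UU$. Suppose $f$ is continuous on $\R^{n-1}$ and $|f(y)|\leq C(1+|y|)^\beta$ with $1<\beta<2$. Then
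\[
w_f(X)=\int_{\R^{n-1}}\big(\Pi(X,y)-z\,\Pi(e_n,y)\big)f(y)\,dy
\]
is harmonic, has boundary values $f$, and is $O((1+|X|)^\beta)$. By reflection and Liouville's theorem, any other harmonic extension of growth $o(|X|^2)$ differs from it by a multiple of $z$. Put
\begin{equation}\label{eq:H}
H(f)=\nabla^2w_f(e_n)=\int\nabla^2\Pi(e_n,y)f(y)\,dy,
\qquad|\nabla^2\Pi(e_n,y)|\leq C(1+|y|)^{-n-1}.
\end{equation}
This is a trace-free symmetric matrix. It vanishes when $f$ is affine.

Let $\cG$ be the set of M\"obius maps $h:\UU\to\BB$. The quotient $FM=\Gamma\backslash\cG$ is the orthonormal frame bundle of $M$. We give it the Haar probability measure $dh$.

\begin{defn}
For $h\in\cG$ set
\[
f_h(x)=\frac{\varphi(h(x))-\varphi(h(\infty))}{|h'(x)|},\qquad H_h=H(f_h),
\qquad\text{and let}\qquad\fc=\frac13\int_{FM}\tr(H_h^3)\,dh .
\]
\end{defn}

Here $|f_h(x)|\leq C(1+|x|)^{2-\alpha}$, locally uniformly in $h$, and $f_h-h^*\varphi$ is trivial. A trivial function of growth $o(|x|^2)$ is affine, so $f_{\gamma h}-f_h$ is affine for $\gamma\in\Gamma$. Thus $H_h$ is a continuous function on $FM$. If $\tau_y$ denotes translation by $y\in\R^{n-1}$, then
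\begin{equation}\label{eq:translate}
H_{h\tau_y}=\nabla^2w_{f_h}(y,1).
\end{equation}

The action of these translations on each of the two components of $FM$ is uniquely ergodic (Veech \cite{Veech}). We need the following standard consequence.

\begin{prop}\label{prop:equi}
Let $F$ be continuous on $FM$ and invariant under $\mathrm O(n-1)$. Let $\chi\geq0$ be a compactly supported continuous function on $\R^{n-1}$ with integral one. Then, uniformly in $h$,
\[
\int\chi(y)F(h\tau_{Ry})\,dy\longrightarrow\int_{FM}F\qquad\text{as }R\to\infty .
\]
\end{prop}

\section{More potential theory}

The results of this section do not involve the group. The first is an improvement-of-flatness lemma of a standard type. The second is the flux identity.

\subsection{Harmonic functions near an almost flat boundary}

\begin{lem}\label{lem:flat}
Let $\delta\leq1/100$ and suppose that $\{z>\delta\}\cap B_1\subset\Omega\cap B_1\subset\{z>-\delta\}$. Let $v\geq0$ be continuous on $B_1$, harmonic in $\Omega\cap B_1$, and zero elsewhere.
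\begin{enumerate}
\item[(a)] If $v\leq2$, then $v\leq C(z+\delta)^+$ in $B_{1/2}$.
\item[(b)] If $|v-z^+|\leq\varepsilon\leq1$, there is a number $a$ with $|a-1|\leq C(\varepsilon+\delta)$ such that
$|v-az^+|\leq C(\varepsilon\theta^2+\delta)$ in $B_\theta$ for all $\theta\leq1/16$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $v$ is subharmonic and vanishes for $z\leq-\delta$. For (a), compare it on $B(-\delta e_n,3/4)\cap\{z>-\delta\}$ with the harmonic function that equals $0$ on the flat part of the boundary and $2$ on the rest.

For (b), consider $w=v-(z-\delta)$ on $B(\delta e_n,1/4)\cap\{z>\delta\}$. It is harmonic and bounded by $\varepsilon+\delta$. By (a), it is $O(\delta)$ on the flat part of the boundary. Splitting the boundary data gives $w=w_1+w_2$, where $|w_1|\leq C\delta$ and $w_2$ vanishes on the flat part. By reflection,
\[
w_2=b(z-\delta)+O\big((\varepsilon+\delta)|X-\delta e_n|^2\big),\qquad|b|\leq C(\varepsilon+\delta).
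\]
This proves (b) for $z>\delta$, with $a=1+b$. For $z\leq\delta$, both $v$ and $az^+$ are $O(\delta)$.
\end{proof}

\subsection{A flux identity}

Let $v$ be positive and harmonic, with $\nabla v\neq0$. Write $D=\nabla^2v$ and
\[
\nu=\frac{\nabla v}{|\nabla v|},\qquad A=\frac{vD}{|\nabla v|^2},\qquad a_k=\langle A^k\nu,\nu\rangle .
\]
The trace-free matrix $A$ does not change when $v$ or the coordinates are rescaled. Define
\[
\cC(A,\nu)=\tr A^3-4a_3+2a_1\tr A^2 .
\]

\begin{lem}\label{lem:flux}
For $s\in\R$, the vector field
\[
Y=|\nabla v|^s\nabla v-s\,v|\nabla v|^{s-2}D\nabla v-s\,v^2|\nabla v|^{s-4}\big(D^2-\tfrac12|D|^2\big)\nabla v
\]
satisfies
\begin{align*}
\langle Y,\nu\rangle&=|\nabla v|^{1+s}\big(1-sa_1-sa_2+\tfrac s2\tr A^2\big),\\
\dive Y&=-s\,\frac{|\nabla v|^{2+s}}{v}\Big(\cC(A,\nu)+s\big(a_2+a_3-\tfrac12a_1\tr A^2\big)\Big).
\end{align*}
\end{lem}

\begin{proof}
The first formula is immediate. Since $v$ is harmonic, $D$ is divergence-free. So is $D^2-\frac12|D|^2$, because $\partial_i(v_{ik}v_{kj})=\frac12\partial_j|D|^2$. Also $\nabla|\nabla v|=D\nu$. Writing $Y=Y_0-sY_1-sY_2$ and $E=|\nabla v|^{2+s}/v$, we obtain
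\begin{align*}
\dive Y_0&=E\,sa_1,\\
\dive Y_1&=E\big(a_1+(s-2)a_2+\tr A^2\big),\\
\dive Y_2&=E\big(2a_2-\tr A^2+(s-4)(a_3-\tfrac12a_1\tr A^2)+\tr A^3\big).
\end{align*}
Combining these gives the second formula.
\end{proof}

Let $\sigma_k$ be the $k$-th elementary symmetric function of the eigenvalues, and let $A_T$ be the compression of $A$ to $\nu^\perp$. The Newton tensors $T_k(A)=\sum_{j\leq k}(-1)^j\sigma_{k-j}(A)A^j$ satisfy $\langle T_k(A)\nu,\nu\rangle=\sigma_k(A_T)$, and they are divergence-free when $A$ is a Hessian (Reilly \cite{Rei}). For trace-free $A$ we have $\tr A^3=3\sigma_3(A)$, and therefore
\begin{equation}\label{eq:newton}
\cC(A,\nu)=4\sigma_3(A_T)-\tfrac13\tr A^3 .
\end{equation}

\section{Proof of the main theorem: initial steps}

The purpose of this section is to prove Theorem \ref{thm:main} with the coefficient written as an integral over the frame bundle.

\begin{prop}\label{prop:third}
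We have $\dim\omega_t^\pm=n-1\pm\fc\,t^3+o(t^3)$.
\end{prop}

Throughout, $t$ is small and nonzero.

\subsection{The limit set at small scales}

\begin{lem}\label{lem:zoom}
There is a compact set $\cG_0\subset\cG$ with the following property. For $p\in\Lambda_t$ and small $r>0$ there are an orthogonal matrix $O$, an element $h\in\cG_0$, and a M\"obius transformation $b$ within $C(|t|+r)$ of the identity, such that the similarity $S(X)=p+rOX$ satisfies
\[
S^{-1}(\Omega_t)=b\,h^{-1}(\Omega_t).
\]
\end{lem}

\begin{proof}
Since $\Lambda_t$ is connected, it contains points $p',p''$ with $|p'-p|=r$ and $|p''-p|\geq1$. Let $S_0(X)=p+rX$. The triple $S_0^{-1}(p,p',p'')$ is uniformly separated in the spherical metric. The group $\Gamma$ acts cocompactly on distinct triples of $\Sp$, and $\xi_t$ is close to the identity. So $\rho_t(\gamma)^{-1}(p,p',p'')$ is also uniformly separated for some $\gamma\in\Gamma$. Hence $k=\rho_t(\gamma)^{-1}S_0$ lies in a fixed compact set, and $S_0^{-1}(\Omega_t)=k^{-1}(\Omega_t)$.

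The set $k^{-1}(\Lambda_t)$ contains $0$ and a point of modulus at least $1/r$. The round sphere $k^{-1}(\Sp)$ therefore passes within spherical distance $C(|t|+r)$ of both $0$ and $\infty$. Choose a M\"obius transformation $b_0$, within $C(|t|+r)$ of the identity, that moves $0$ and $\infty$ onto this sphere. Then $b_0^{-1}k^{-1}(\BB)=O(\UU)$ for an orthogonal matrix $O$. Take $h=kb_0O$ and $b=O^{-1}b_0O$.
\end{proof}

Fix such a similarity $S=S_{p,r}$ for each $p$ and $r$, and put $\nu(p,r)=Oe_n$. By \eqref{eq:annulus}, the domain $S^{-1}(\Omega_t)$ satisfies the hypothesis of Lemma \ref{lem:flat} with $\delta=C(|t|+r)$. In particular $\Omega_t$ is regular for the Dirichlet problem, so $v$ is continuous across $\Lambda_t$. It also follows that the vectors $\nu(p,r)$ at two comparable scales differ by at most $C(|t|+r)$.

\subsection{First variation of Green's function}

\begin{lem}\label{lem:linear}
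There is $r_*(t)\in(0,|t|]$ with the following property. For $p\in\Lambda_t$ and $r\leq r_*(t)$ there is $a(p,r)>0$ such that the function
\[
V_{p,r}=\frac{v\circ S_{p,r}}{a(p,r)\,r}
\]
satisfies
\begin{equation}\label{eq:growth}
|V_{p,r}-z^+|\leq C|t|R^{3/2}\quad\text{in }B_R,\qquad1\leq R\leq r_*(t)/r .
\end{equation}
Moreover, for $2r\leq r_*(t)$,
\begin{equation}\label{eq:measure}
\frac{a(p,2r)}{a(p,r)}=1+O(t),\qquad C^{-1}\leq\frac{\omega_t(B(p,r))}{a(p,r)\,r^{n-1}}\leq C .
\end{equation}
\end{lem}

\begin{proof}
Let $r_k=\theta^k|t|^{1/2}$. We choose $a(p,r_k)$ inductively and write $\varepsilon_k=\sup_{B_1}|V_{p,r_k}-z^+|$. By \eqref{eq:annulus}, $v$ lies between the Green's functions of the balls $B_{1\pm C|t|}$. This gives a choice with $\varepsilon_0\leq C|t|^{1/2}$. Lemma \ref{lem:flat}(b) then gives choices with
\[
\varepsilon_{k+1}\leq C\theta\varepsilon_k+C\theta^{-1}(|t|+r_k).
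\]
Fix $\theta\leq1/16$ with $C\theta\leq1/2$. Then $\varepsilon_k\leq C(|t|+2^{-k}|t|^{1/2})$. This proves \eqref{eq:growth} for $R=1$ at all sufficiently small scales $r_k$, and hence at the intermediate scales.

Comparing the scales $r$ and $2r$ yields
\[
|a(p,2r)\nu(p,2r)-a(p,r)\nu(p,r)|\leq C|t|\,a(p,r).
\]
After $j$ doublings the relative change is at most $(1+C|t|)^j-1\leq C|t|2^{j/2}$, which proves \eqref{eq:growth}. Finally, for a fixed bump function $\zeta$ supported in $B_1$,
\[
\int\zeta\circ S^{-1}\,d\omega_t=a\,r^{n-1}\int V_{p,r}\,\Delta\zeta=a\,r^{n-1}\Big(\int_{z=0}\zeta+O(t)\Big).
\]
This proves \eqref{eq:measure}.
\end{proof}

\begin{prop}\label{prop:blowup}
Let $t_j\to0$, $p_j\in\Lambda_{t_j}$ and $r_j\leq|t_j|\,r_*(t_j)$. Put $V_j=V_{p_j,r_j}$. After passing to a subsequence, there is $h\in\cG$ such that
\[
t_j^{-1}\nabla^2V_j\longrightarrow\nabla^2w_{f_h}\qquad\text{locally uniformly in }\UU .
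\]
\end{prop}

\begin{proof}
By \eqref{eq:growth}, a subsequence of $W_j=(V_j-z)/t_j$ converges in $\UU$ to a harmonic function $W$ with $|W|\leq C(1+|X|)^{3/2}$. Let $h_j,b_j$ be given by Lemma \ref{lem:zoom}. Since $r_j\leq|t_j|$, we may assume that $h_j\to h$ and that $b_j=\exp(t_jZ_j)$ with $Z_j$ convergent in the Lie algebra.

The boundary of the rescaled domain is parametrized by $x\mapsto b_jh_j^{-1}\xi_{t_j}h_j(x)$. This map is uniformly close to the identity in the spherical metric. Locally uniformly in $x$, its $z$-coordinate is $-t_j(f(x)+o(1))$, where $f-h^*\varphi$ is trivial.

We claim that $W$ has boundary values $f$. Fix $x_0$ and a small $\eta>0$, and let $\epsilon(\eta)$ be $\eta$ plus the oscillation of $f$ on $B(x_0,2\eta)$. For large $j$, the part of the boundary in $B((x_0,0),\eta)$ lies in the slab
\[
|z+t_jf(x_0)|<|t_j|\,\epsilon(\eta).
\]
Within this ball, the rescaled domain contains everything above the slab and nothing below it. Let $X_j$ be the point of the upper face of the slab over $x_0$. Lemma \ref{lem:flat}(a), applied at scale $\eta/2$, shows that $0\leq V_j\leq C|t_j|\epsilon(\eta)$ on the upper face within $\eta/8$ of $X_j$. So $W_j=f(x_0)+O(\epsilon(\eta))$ there. On the half-ball above this disc, $W_j$ is bounded independently of $j$ and $\eta$. The maximum principle gives
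\[
|W_j(X)-f(x_0)|\leq C\epsilon(\eta)+C(x_0)\,|X-X_j|/\eta
\]
on the half-ball. Let $j\to\infty$, then $X\to(x_0,0)$, and then $\eta\to0$. The claim follows.

In particular $f=o(|x|^2)$. The trivial function $f-f_h$ is therefore affine, and $\nabla^2W=\nabla^2w_{f_h}$.
\end{proof}

\subsection{The third variation of the dimension}

\begin{lem}\label{lem:mean}
We have $\int_{FM}\cC(H_h,e_n)\,dh=-\fc$.
\end{lem}

\begin{proof}
By \eqref{eq:newton}, we must show that $\sigma_3((H_h)_T)$ has mean zero. Fix $h$ and put $w(y)=w_{f_h}(y,1)$. By \eqref{eq:translate}, $(H_{h\tau_y})_T=\nabla^2w(y)$, and this matrix is bounded. Since $w=O(|y|^{2-\alpha})$, interpolation gives $\nabla w=O(|y|^{1-\alpha/2})$. Now
\[
3\sigma_3(\nabla^2w)=\dive\big(T_2(\nabla^2w)\nabla w\big).
\]
Its average against a smooth bump of radius $R$ is therefore $O(R^{-\alpha/2})$. Proposition \ref{prop:equi} finishes the proof.
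\end{proof}

Choose $\lambda_0(t)$ so that $\{0<v\leq e^{\lambda_0(t)}\}$ lies within distance $|t|\,r_*(t)$ of $\Lambda_t$. For a point $X$ of this set, let $p$ be a nearest point of $\Lambda_t$ and let $r=|X-p|$. Then $S_{p,r}^{-1}(X)$ is a unit vector, and the unit ball around it lies in the rescaled domain. So it tends to $e_n$ as $t\to0$. By \eqref{eq:growth} and interior estimates,
\begin{equation}\label{eq:Asmall}
\nabla v(X)\neq0,\qquad|A(X)|\leq C|t| .
\end{equation}
For $\lambda\leq\lambda_0(t)$ and $|s|\leq1$, we equip the compact hypersurface $\Sigma_\lambda=\{v=e^\lambda\}$ with the measure $\mu=|\nabla v|^{1+s}\,d\mathrm{Area}$. We write $m_s(\lambda)$ for its total mass and $\cC$ for the function $\cC(A,\nu)$.

\begin{lem}\label{lem:average}
Uniformly in $\lambda\leq\lambda_0(t)$ and $|s|\leq1$,
\[
\frac1{m_s(\lambda)}\int_{\Sigma_\lambda}\cC\,d\mu=-\fc\,t^3+o(t^3).
\]
\end{lem}

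\begin{proof}
Fix $\eta>0$ and a continuous $\chi\geq0$, supported in $[0,1)$, with $\chi(0)>0$ and $\int_{\R^{n-1}}\chi(|y|)\,dy=1$. By Proposition \ref{prop:equi} and Lemma \ref{lem:mean}, we can choose $R$ so that
\[
\Big|\int\chi(|y|)\,\cC(H_{h\tau_{Ry}},e_n)\,dy+\fc\Big|<\eta\qquad\text{for all }h .
\]
Put $\ell=v/|\nabla v|$. For $X,X'\in\Sigma_\lambda$, let $k(X,X')$ be the multiple of $\chi\big(|X'-X|/(R\ell(X))\big)$ that satisfies $\int k(X,X')\,d\mu(X')=1$. We claim that, for small $t$ and all $\lambda,s,X$,
\begin{equation}\label{eq:kernel}
\Big|t^{-3}\int k(X,X')\,\cC(X')\,d\mu(X')+\fc\Big|\leq\eta,
\qquad\Big|\int k(X',X)\,d\mu(X')-1\Big|\leq\eta .
\end{equation}

Otherwise, take a sequence of counterexamples with $t\to0$ and rescale around $X$ as above. By \eqref{eq:growth}, the level sets converge smoothly on bounded sets to the plane $z=1$. The rescaled measures $\mu$ converge to Lebesgue measure, and $\ell\to1$. By Proposition \ref{prop:blowup} and \eqref{eq:translate}, along a subsequence $t^{-3}\cC$ converges to the function $y\mapsto\cC(H_{h\tau_y},e_n)$. So the first inequality holds eventually.

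The same rescaling around $X'$ shows that $\ell(X')/\ell(X)\to1$ whenever $k(X',X)>0$. The second integral thus involves only a bounded part of the rescaled picture, and it tends to $1$. This proves \eqref{eq:kernel}.

Now integrate the first inequality over $X$, and use Fubini's theorem, the second inequality and $|\cC|\leq C|t|^3$. The resulting error is at most $C\eta|t|^3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:third}]
Fix $\eta>0$ and take $s=\pm|t|^{3/2}$. Let $\Phi(\lambda)$ be the flux through $\Sigma_\lambda$ of the field $Y$ from Lemma \ref{lem:flux}. By that lemma, \eqref{eq:Asmall} and the coarea formula,
\[
\Phi=m_s\,(1+O(st)),\qquad\Phi'=-s\int_{\Sigma_\lambda}\big(\cC+O(st^2)\big)\,d\mu .
\]
Since $st^2=o(t^3)$, Lemma \ref{lem:average} gives $|(\log\Phi)'-s\,\fc\,t^3|\leq\eta|s||t|^3$ for small $t$. Fix such a $t$. For large integers $k$ we obtain
\begin{equation}\label{eq:moment}
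m_s(-k)\leq C_t\exp\big(k(-s\,\fc\,t^3+\eta|s||t|^3)\big).
\end{equation}

By \eqref{eq:measure}, for each $p\in\Lambda_t$ and each large $k$ there is a dyadic radius $r=r_k(p)$ with
\[
2e^{-k}\leq a(p,r)\,r\leq6e^{-k}.
\]
Write $a_k(p)=a(p,r)$. By \eqref{eq:growth}, $\Sigma_{-k}\cap B(p,r)$ contains a graph of area comparable to $r^{n-1}$ on which $|\nabla v|$ is comparable to $a_k(p)$. Hence
\[
\omega_t(B(p,5r))\leq C\,a_k(p)^{-s}\,\mu\big(\Sigma_{-k}\cap B(p,r)\big).
\]
By the Vitali covering lemma and \eqref{eq:moment}, the set of $p$ with
\[
s\log a_k(p)>k\big(-s\,\fc\,t^3+2\eta|s||t|^3\big)
\]
has outer measure at most $C_t\,e^{-k\eta|s||t|^3}$. Apply the Borel--Cantelli lemma for both signs of $s$. For almost every $p$, the number $\vartheta_k=k^{-1}\log a_k(p)$ eventually satisfies $|\vartheta_k+\fc\,t^3|\leq2\eta|t|^3$.

Now $\log r_k(p)=-k(1+\vartheta_k)+O(1)$. So \eqref{eq:measure} gives, as $k\to\infty$,
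\[
\frac{\log\omega_t(B(p,r_k(p)))}{\log r_k(p)}=n-1-\frac{\vartheta_k}{1+\vartheta_k}+o(1).
\]
Consecutive radii are comparable. The lower and upper pointwise dimensions are therefore within $2\eta|t|^3+Ct^6$ of $n-1+\fc\,t^3$. The statement for $\omega_t^-$ follows on replacing $\varphi$ by $-\varphi$.
\end{proof}

\section{Computation of the variations for a model case}

Our model case is bending. In this section we write $B$ and $H_h$ as sums over hyperplanes and estimate the terms. In this section and the next, constants depend only on $n$.

\subsection{Setting up the deformation}

Let $N\subset M$ be a closed embedded totally geodesic hypersurface, and let $\cP$ be the set of its lifts to $\BB$. We assume that distinct lifts are at distance at least $2L$, where $L\geq1$, and that no lift contains $0$.

For $P\in\cP$, let $D_P\subset\Sp$ be the cap cut off by $P$ on the side away from $0$. Let $\exp(tZ_P)$ be the M\"obius rotation by the angle $t$ about the $(n-2)$-sphere $\partial P$, in the direction that moves $D_P$ outward. The bending deformation of Johnson and Millson \cite{JM} is
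\[
\rho_t(\gamma)=\exp(tZ_{P_1})\cdots\exp(tZ_{P_k})\,\gamma ,
\]
where $P_1,\dots,P_k$ are the lifts crossed in turn by the segment from $0$ to $\gamma(0)$. Let $\psi_P$ be the outward component of $Z_P$ on $D_P$, extended by zero to $\Sp$.

\begin{lem}\label{lem:sum}
The outward displacement is $\varphi=\sum_P\psi_P$, and
\[
\sum_P|\psi_P(p)-\psi_P(p')|\leq C|p-p'|^{1/2}.
\]
\end{lem}

\begin{proof}
If $D_P$ has angular radius $\theta_P\leq\pi/2$, then $\psi_P=(\cos\theta-\cos\theta_P)^+/\sin\theta_P$, where $\theta$ is the angle from the center of the cap. So $\psi_P$ is $1$-Lipschitz, and it is bounded by $\theta_P\leq Ce^{-d(0,P)}$. The caps containing $p$ correspond to the lifts crossed by the ray from $0$ to $p$, and the $j$-th of these is at distance at least $2(j-1)$ from $0$. Hence $\psi=\sum\psi_P$ converges, and the displayed sum is at most $C\sum_j\min(|p-p'|,e^{-2j})\leq C|p-p'|^{1/2}$.

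Moving the base point from $0$ to $\gamma(0)$ replaces $D_P$ by its complement and $Z_P$ by $-Z_P$ exactly for $P=P_1,\dots,P_k$. So $\psi-\gamma_*\psi$ is the outward component of $\sum_iZ_{P_i}$. By equivariance of $\xi_t$, the same holds for $\varphi-\gamma_*\varphi$. The continuous function $\varphi-\psi$ is thus fixed by every $\gamma^*$. It vanishes at the fixed points of each $\gamma\neq1$, since $|\gamma'|\neq1$ there. These points are dense, so $\varphi=\psi$.
\end{proof}

Let $B^P$ and $H_h^P$ be defined as in Section 2, with $\psi_P$ in place of $\varphi$. By Lemma \ref{lem:sum} and dominated convergence,
\[
B=\sum_PB^P,\qquad H_h=\sum_PH_h^P .
\]

\subsection{The contribution of one hyperplane}

\begin{lem}\label{lem:BP}
Let $\varrho$ be the signed distance to $P$. There is $b_n>0$ with
\[
B^P=b_n(\cosh\varrho)^{-n}(n\,d\varrho^2-g).
\]
\end{lem}

\begin{proof}
By symmetry, the function in \eqref{eq:B} has the form $u(\varrho)>0$. On the orthogonal complement of $\nabla\varrho$, the tensor $B^P$ equals $-b\,g$ with $b=u-u'\tanh\varrho$. Since $B^P$ is trace-free, $u''-u=(n-1)b$. It follows that $b'=-nb\tanh\varrho$, and $b(0)=u(0)>0$.
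\end{proof}

Suppose that $h^{-1}(\partial P)\subset\R^{n-1}$ is the sphere with center $c$ and radius $R$. The outward component of $h^*Z_P$ is a trivial function that vanishes on this sphere with unit slope, so it equals $\pm(R^2-|y-c|^2)/2R$. For either sign,
\begin{equation}\label{eq:cap}
H_h^P=H(f_{c,R}),\qquad f_{c,R}(y)=\frac{(R^2-|y-c|^2)^+}{2R}.
\end{equation}
If the sphere is a plane, we put $R=\infty$; the function is then the distance to the plane on one side and zero on the other.

\begin{lem}\label{lem:HP}
Let $\mathsf g_h(\tau)=h(e^\tau e_n)$ be the geodesic determined by $h$. Then
\[
|H_h^P|\leq C\int_0^\infty e^{-\tau/2}\,e^{-n\,d(\mathsf g_h(\tau),P)}\,d\tau .
\]
\end{lem}

\begin{proof}
Let $T-1$ be the Euclidean distance from $0$ to $h^{-1}(\partial P)$. We first show that
\begin{equation}\label{eq:Hbound}
|H_h^P|\leq C\,T^{-1/2}\min(1,R/T)^n .
\end{equation}
If $R\leq T/4$, then $1+|y|\geq3T/4$ on the support of $f_{c,R}$, and $\int f_{c,R}\leq CR^n$. So \eqref{eq:H} gives the bound $CT^{-n-1}R^n$. If $R>T/4$, then $f_{c,R}$ is $1$-Lipschitz and has Hessian at most $4/T$ on $\{|y|<T-1\}$. After subtracting an affine function, it is bounded by
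\[
C(1+|y|)\min\big(1,(1+|y|)/T\big)\leq C\,T^{-1/2}(1+|y|)^{3/2}.
\]
Again \eqref{eq:H} gives \eqref{eq:Hbound}.

The hyperplane $h^{-1}(P)$ contains a point of height $\min(R,T)/2$ and Euclidean norm at most $CT$. Its distance from $Te_n$ is therefore at most $\log\big(T/\min(R,T)\big)+C$. Integrating over $\log T\leq\tau\leq\log T+1$ proves the lemma.
\end{proof}

\section{Evaluation on the half-space for the model case}

We now show that both cubic integrals are positive when the collar is wide.

\begin{prop}\label{prop:model}
There are constants $I_n,J_n>0$ such that, for the bending deformation of Section 5,
\[
\fc=\frac{\vol N}{\vol M}\big(I_n+O(e^{-L/2})\big),\qquad
\int_M\tr B^3\,d\vol=\vol N\,\big(J_n+O(e^{-L})\big).
\]
\end{prop}

The sign of $I_n$ comes from the following computation for a single cap.

\begin{lem}\label{lem:radial}
Let $w$ be the Poisson integral of $f_{0,1}$, let $r=|x|$, and let $q=-\partial_rw$. Then
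\[
\int_0^\infty z^2\int_{\R^{n-1}}\tr(\nabla^2w)^3\,dx\,dz=(n-2)\int_{\UU}\frac{q^3}{r}\,dX>0 .
\]
\end{lem}

\begin{proof}
At each height, $w$ is a convolution of radially decreasing functions. So $q\geq0$, and $q$ is not identically zero. Since $f_{0,1}$ is Lipschitz with compact support,
\[
|q|+z|\nabla^2w|\leq C(1+|X|)^{-n}.
\]
Together with $q=O(r)$ at each height, this justifies the integrations by parts below.

Put $m=n-2$. The Hessian has the eigenvalue $-q/r$ with multiplicity $m$. Its block in the $(r,z)$-plane has trace $mq/r$ and determinant $-(q_z^2+q_rw_{zz})$. Therefore
\[
\sigma_3(\nabla^2w)=\frac{mq}{r}\,(q_z^2+q_rw_{zz})+\frac{m(m^2-1)}{3}\,\frac{q^3}{r^3}.
\]
Using $\partial_rw_{zz}=-q_{zz}$ and $w_{zz}=q_r+mq/r$, we find
\begin{align*}
\int_0^\infty r^{m-1}qq_rw_{zz}\,dr
&=\frac12\int_0^\infty r^{m-1}q^2q_{zz}\,dr-\frac{m-1}2\int_0^\infty r^{m-2}q^2w_{zz}\,dr\\
&=\frac12\int_0^\infty r^{m-1}q^2q_{zz}\,dr-\frac{m^2-1}3\int_0^\infty r^{m-3}q^3\,dr .
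\end{align*}
Since $qq_z^2+\frac12q^2q_{zz}=\frac16(q^3)_{zz}$, it follows that
\[
\int_0^\infty\tr(\nabla^2w)^3\,r^m\,dr=\frac m2\,\frac{d^2}{dz^2}\int_0^\infty q^3r^{m-1}\,dr .
\]
Multiply by $z^2$ and integrate by parts twice in $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
We begin with the interaction between different lifts. For any $X\in\BB$, the points of the various $P\in\cP$ nearest to $X$ are $2$-separated. So at most $Ce^{(n-1)\varrho}$ lifts are within distance $\varrho$ of $X$, and
\begin{equation}\label{eq:count}
\sum_{d(X,P)\geq\varrho}e^{-n\,d(X,P)}\leq Ce^{-\varrho}\qquad(\varrho\geq0).
\end{equation}
Let $P_0$ be a lift nearest to $\mathsf g_h(0)$. Every other lift is at distance at least $L$ from this point. Use Lemma \ref{lem:HP} and \eqref{eq:count}, and split the integral at $\tau=L/2$. This gives
\[
\sum_P|H_h^P|\leq C,\qquad\sum_{P\neq P_0}|H_h^P|\leq Ce^{-L/2}.
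\]
Consequently
\[
\Big|\tr H_h^3-\sum_P\tr(H_h^P)^3\Big|\leq Ce^{-L/2}\sum_P|H_h^P| .
\]
By Lemma \ref{lem:HP}, the invariance of $dh$ under the geodesic flow, and Fermi coordinates around $N$,
\[
\int_{FM}\sum_P|H_h^P|\,dh\leq C\,\frac{\vol N}{\vol M}\int_\R e^{-n|\varrho|}\cosh^{n-1}\varrho\,d\varrho\leq C\,\frac{\vol N}{\vol M}.
\]
The interaction terms thus have the required size, and the integrals below converge absolutely.

It remains to integrate $\sum_P\tr(H_h^P)^3$. The functional $F\mapsto\int_{FM}\sum_PF(h^{-1}P)\,dh$ is an isometry-invariant Radon measure on the space of hyperplanes of $\UU$. It is therefore a multiple of $dc\,dR/R^n$. On the hyperplanes within distance one of $e_n$, its value is the proportion of $M$ occupied by the $1$-neighborhood of $N$. So the multiple is $c_n'\vol N/\vol M$, with $c_n'>0$.

By scaling, $H(f_{c,R})=z\nabla^2w(x,z)$ at the point $(x,z)=(-c/R,1/R)$. In these coordinates $dc\,dR/R^n=dx\,dz/z$. By \eqref{eq:cap},
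\[
\int_{FM}\sum_P\tr(H_h^P)^3\,dh=c_n'\,\frac{\vol N}{\vol M}\int_\UU z^2\tr(\nabla^2w)^3\,dX .
\]
Lemma \ref{lem:radial} now proves the first formula.

For the second, Lemma \ref{lem:BP} and \eqref{eq:count} give $|\tr B^3-\sum_P\tr(B^P)^3|\leq Ce^{-L}\sum_P|B^P|$. Integration in Fermi coordinates yields the formula, with
\[
J_n=n(n-1)(n-2)\,b_n^3\int_\R(\cosh\varrho)^{-2n-1}\,d\varrho>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
We use the classical construction of totally geodesic hypersurfaces in congruence quotients (compare Millson \cite{Mil}). Let $\Gamma$ be the principal congruence subgroup of level $k\geq3$ in the statement. It is torsion-free and cocompact. Let $P$ be the hyperplane $x_1=0$, with unit normal $e_1$.

For $\gamma\in\Gamma$ we have $\langle\gamma e_1,e_1\rangle=1+k\beta$ with $\beta\in\mathbb Z[\sqrt2]$. The Galois conjugate form is positive definite, so the conjugate $\beta'$ satisfies $|1+k\beta'|\leq1$. If $\beta=0$, the equality case of the Cauchy--Schwarz inequality gives $\gamma e_1=e_1$. Otherwise $|\beta\beta'|\geq1$ and $|\beta'|\leq2/k$, so that
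\[
\cosh d(P,\gamma P)=|1+k\beta|\geq k^2/2-1 .
\]
Thus $P$ projects to a closed embedded hypersurface, and $L\to\infty$ as $k\to\infty$. For large $k$, Proposition \ref{prop:model} gives $\fc>0$. The theorem follows from Proposition \ref{prop:third}.
\end{proof}

\section{The general case}

We return to an arbitrary deformation and show that $\fc$ is a universal multiple of the mean of $\tr B^3$.

\subsection{Cubic integrals of a Codazzi tensor}

\begin{lem}\label{lem:cubic}
Let $\mathcal Q$ be an $\mathrm O(n)$-invariant homogeneous cubic polynomial in $B,\nabla B,\dots,\nabla^kB$. There is a constant $c(\mathcal Q)$ such that
\[
\int_M\mathcal Q=c(\mathcal Q)\int_M\tr B^3
\]
for every trace-free Codazzi tensor $B$ on every closed hyperbolic $n$-manifold $M$.
\end{lem}

\begin{proof}
By Weyl's theorem on orthogonal invariants, $\mathcal Q$ is a linear combination of complete contractions of products $\nabla^{j_1}B\otimes\nabla^{j_2}B\otimes\nabla^{j_3}B$. We use induction on $j_1+j_2+j_3$.

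The curvature is constant. So, modulo terms with fewer derivatives, each $\nabla^jB$ is totally symmetric and trace-free. In particular, $\Delta\nabla^jB$ is a universal linear expression in derivatives of $B$ of order at most $j$. Modulo lower terms, a contraction is then described by three numbers $l_1\geq l_2\geq l_3$, where $l_i$ counts the pairs of indices joining the two factors other than the $i$-th. Each factor has at least two indices, so $l_2+l_3\geq2$. The type $(1,1,1)$ is $\tr B^3$.

In any other type $l_1\geq2$. The second and third factors carry $l_1+l_3-2$ and $l_1+l_2-2$ derivatives. Both numbers are positive unless the type is $(2,2,0)$. When they are positive, the contraction has the form $K_1\cdot\nabla^iK_2\cdot\nabla_iK_3$, and
\[
2\int K_1\cdot\nabla^iK_2\cdot\nabla_iK_3=\int\big(\Delta K_1\cdot K_2\cdot K_3-K_1\cdot\Delta K_2\cdot K_3-K_1\cdot K_2\cdot\Delta K_3\big).
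\]
By the remark on $\Delta$, the right side involves fewer derivatives. Finally, $B$ is divergence-free, so the type $(2,2,0)$ gives
\[
\int B^{ij}B^{kl}\,\nabla_i\nabla_jB_{kl}=-\int B^{ij}\,\nabla_iB^{kl}\,\nabla_jB_{kl}.
\]
The right side has type $(2,1,1)$, which we have already reduced.
\end{proof}

\subsection{End of the proof}

\begin{lem}\label{lem:jets}
For $k\geq2$, the spherical harmonic components of $\varphi$ of degrees $2,\dots,k$ are universal linear functions of the $(k-2)$-jet of $B$ at $0$.
\end{lem}

\begin{proof}
Let $\varphi$ be a spherical harmonic of degree $j$. The Gegenbauer expansion of $|X-p|^{-2n}$ shows that
\[
u(rp)=c_jr^j(1+O(r^2))\,\varphi(p),\qquad c_j>0 .
\]
Hence the $k$-jet of $u$ at $0$ depends only on the components of degree at most $k$, and it determines them. The components of degree at most one do not affect $B$, so we may remove them. Then the $1$-jet of $u$ vanishes, and the equation $\Hess_gu=B+ug$ determines the $k$-jet of $u$ from the $(k-2)$-jet of $B$.
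\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $h_0\in\cG$ with $h_0(e_n)=0$. Write each $h\in\cG$ as $Qh_0$, with $Q$ an isometry of $\BB$. Then $H_h=\Theta(Q^*\varphi)$, where
\[
\Theta(\psi)=H\big((\psi\circ h_0-\psi(h_0(\infty)))/|h_0'|\big).
\]
The linear map $\Theta$ depends only on $n$ and vanishes on trivial functions.

Let $\chi_j\geq0$ be polynomial functions on $\mathrm O(n)$ that form an approximate identity. Set
\[
H^{(j)}_{Qh_0}=\int_{\mathrm O(n)}\chi_j(k)\,H_{Qkh_0}\,dk=\Theta\Big(\int_{\mathrm O(n)}\chi_j(k)\,(Q^*\varphi)\circ k\,dk\Big).
\]
Because $\chi_j$ is a polynomial, the last integral depends only on finitely many spherical harmonic components of $Q^*\varphi$. By Lemma \ref{lem:jets}, $H^{(j)}_{Qh_0}$ is a universal linear function of a finite jet of $Q^*B$ at $0$. Averaging $\tr(H^{(j)})^3$ over the fibers of $FM\to M$ therefore gives an invariant cubic polynomial in the jet of $B$. By Lemma \ref{lem:cubic},
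\[
\frac13\int_{FM}\tr(H^{(j)}_h)^3\,dh=\frac{\kappa^{(j)}}{\vol M}\int_M\tr B^3\,d\vol ,
\]
where $\kappa^{(j)}$ depends only on $n$ and $j$.

Since $H$ is continuous on $FM$, the left side tends to $\fc$ as $j\to\infty$. Apply this first to one of the examples of Section 6 with $L$ large. Both $\fc$ and $\int\tr B^3$ are then positive, by Proposition \ref{prop:model}. So $\kappa^{(j)}$ converges to a number $\kappa_n>0$; letting $L\to\infty$ shows that $\kappa_n=I_n/J_n$. For an arbitrary deformation we conclude that
\[
\fc=\frac{\kappa_n}{\vol M}\int_M\tr B^3\,d\vol .
\]
Theorem \ref{thm:main} now follows from Proposition \ref{prop:third}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BaJ} M. Badger and R. Jain, Universal dimension drop for harmonic measure, arXiv:2612.15393 (2026).

\bibitem{BiJ} C. J. Bishop and P. W. Jones, Hausdorff dimension and Kleinian groups, \emph{Acta Math.} 179 (1997), 1--39.

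\bibitem{Bou} J. Bourgain, On the Hausdorff dimension of harmonic measure in higher dimension, \emph{Invent. Math.} 87 (1987), 477--483.

\bibitem{Bowen} R. Bowen, Hausdorff dimension of quasi-circles, \emph{Publ. Math. IH\'ES} 50 (1979), 11--25.

\bibitem{BCLS} M. Bridgeman, R. Canary, F. Labourie and A. Sambarino, The pressure metric for Anosov representations, \emph{Geom. Funct. Anal.} 25 (2015), 1089--1179.

\bibitem{BT} M. Bridgeman and E. Taylor, An extension of the Weil--Petersson metric to quasi-Fuchsian space, \emph{Math. Ann.} 341 (2008), 927--943.

\bibitem{JM} D. Johnson and J. J. Millson, Deformation spaces associated to compact hyperbolic manifolds, in \emph{Discrete Groups in Geometry and Analysis}, Progr. Math. 67, Birkh\"auser, 1987, 48--106.

\bibitem{KT} C. E. Kenig and T. Toro, Harmonic measure on locally flat domains, \emph{Duke Math. J.} 87 (1997), 509--551.

\bibitem{Laf} J. Lafontaine, Modules de structures conformes plates et cohomologie de groupes discrets, \emph{C. R. Acad. Sci. Paris S\'er. I} 297 (1983), 655--658.

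\bibitem{LVV} J. L. Lewis, G. C. Verchota and A. L. Vogel, Wolff snowflakes, \emph{Pacific J. Math.} 218 (2005), 139--166.

\bibitem{Mak} N. G. Makarov, On the distortion of boundary sets under conformal mappings, \emph{Proc. London Math. Soc.} 51 (1985), 369--384.

\bibitem{McM} C. T. McMullen, Thermodynamics, dimension and the Weil--Petersson metric, \emph{Invent. Math.} 173 (2008), 365--425.

\bibitem{Mil} J. J. Millson, On the first Betti number of a constant negatively curved manifold, \emph{Ann. of Math.} 104 (1976), 235--247.

\bibitem{PUZ} F. Przytycki, M. Urba\'nski and A. Zdunik, Harmonic, Gibbs and Hausdorff measures on repellers for holomorphic maps, I, \emph{Ann. of Math.} 130 (1989), 1--40.

\bibitem{Rei} R. C. Reilly, On the Hessian of a function and the curvatures of its graph, \emph{Michigan Math. J.} 20 (1973), 373--383.

\bibitem{Veech} W. A. Veech, Unique ergodicity of horospherical flows, \emph{Amer. J. Math.} 99 (1977), 827--859.

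\bibitem{Wolff} T. H. Wolff, Counterexamples with harmonic gradients in $\R^3$, in \emph{Essays on Fourier Analysis in Honor of Elias M. Stein}, Princeton Univ. Press, 1995, 321--384.

\end{thebibliography}

\end{document}
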